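\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{ithe}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wed}{\mathord{\wedge}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}

\title{Density of hyperbolicity for sectionally dissipative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that hyperbolicity is $C^1$-dense among sectionally dissipative diffeomorphisms, in every dimension. So the Newhouse phenomenon, in the form given to it by Palis and Viana, does not exist in the $C^1$ topology. As an application, a chain recurrence class of a generic diffeomorphism is hyperbolic unless it is accumulated by periodic orbits with at least two unstable directions.
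\end{abstract}

\section{Introduction}

\subsection{Hyperbolicity and Dissipation}

Let $f$ be a diffeomorphism of a closed manifold $M$ of dimension $d\ge 2$. We write $\lambda_1\le\dots\le\lambda_d$ for the Lyapunov exponents of an ergodic measure or of a periodic orbit, and $R(f)$ for the chain recurrent set.

Bochi and Bonatti \cite{BB} determined which spectra a long periodic orbit acquires under small perturbations. In particular, $\lambda_{d-1}$ and $\lambda_d$ can be replaced by their average whenever no dominated splitting separates them. The effect depends on the sign of the sum. If $\lambda_{d-1}+\lambda_d\ge0$, a second unstable direction appears, and this opens the way to robust heterodimensional cycles and to universal dynamics. If $\lambda_{d-1}+\lambda_d<0$, one only obtains sinks. In the $C^2$ topology the second situation is enough to prevent hyperbolicity on open sets, by the theorems of Newhouse \cite{New} and Palis--Viana \cite{PV}.

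\begin{ques}\label{q.main}
Can a system in which $\lambda_{d-1}+\lambda_d$ is always negative be $C^1$-robustly non-hyperbolic?
\end{ques}

On surfaces, a negative answer is the dissipative case of Smale's conjecture on the $C^1$ density of hyperbolicity. In higher dimension it is a case of the conjecture of Bonatti and D\'iaz \cite{BD}, according to which every diffeomorphism is approximated by hyperbolic ones or by ones with robust heterodimensional cycles. Indeed, such a system has no heterodimensional cycle, since each of its saddles has a single unstable direction.

\subsubsection{The Main Result}

An open set $V=A\setminus\bar B$ is \emph{filtrating} if $A$ and $B$ are open, $f(\bar A)\subset A$ and $f(\bar B)\subset B$. Trapping regions are examples. We say that $f$ is \emph{sectionally dissipative} on $V$ if $\lambda_{d-1}+\lambda_d<0$ for every ergodic measure supported in $V$. This holds, for instance, if $Df$ contracts all two-dimensional areas on $\bar V$.

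\begin{ithe}\label{t.main}
Let $f$ be a $C^1$ diffeomorphism that is sectionally dissipative on a filtrating set $V$. Then $f$ is $C^1$-approximated by $C^\infty$ diffeomorphisms $g$ such that $R(g)\cap V$ is hyperbolic.
\end{ithe}

The strength of the dissipation plays no role, and no dominated splitting is assumed. The hypothesis cannot be removed when $d\ge3$, because of robust cycles \cite{BD} and robust tangencies \cite{Asa}.

\subsubsection{Earlier Work}

Pujals and Sambarino proved that $f$ is approximated by systems that are hyperbolic \emph{or have a homoclinic tangency}, first on surfaces \cite{PS1} and then in sectionally dissipative attracting regions \cite{PS2}. Theorem~\ref{t.main} removes the second alternative. Moreira \cite{Mor} showed that regular Cantor sets have no $C^1$-stable intersections, which disposes of tangencies between given horseshoes of a surface. Matheus, Moreira and Pujals \cite{MMP} used this to obtain density of hyperbolicity in a class of planar skew products that model the H\'enon map.

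Two difficulties remain beyond these results. The critical set may be recurrent, so that no fixed hyperbolic set accounts for the tangencies. Moreover, when $d\ge3$ the transversal structure of the unstable manifolds is not a regular Cantor set: its pieces may overlap in projection, and it may lack the gaps on which Moreira's argument relies.

\subsection{Consequences}

Hyperbolicity of $R(g)\cap V$ is an open condition. Every chain recurrence class has a basis of filtrating neighborhoods, which can be taken from a countable family. So Theorem~\ref{t.main} gives:

\begin{coro}\label{c.generic}
For a $C^1$-generic diffeomorphism, a chain recurrence class on which all ergodic measures satisfy $\lambda_{d-1}+\lambda_d<0$ is an isolated hyperbolic set. In particular, sinks do not accumulate on it.
\end{coro}

Combining this with \cite{BB}, we can replace dissipation by a condition on indices alone.

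\begin{ithe}\label{t.index}
Let $f$ be a $C^1$-generic diffeomorphism of a closed manifold, and let $\mathcal C$ be a chain recurrence class. Either $\mathcal C$ is hyperbolic, or every neighborhood of $\mathcal C$ contains periodic orbits with at least two unstable directions.
\end{ithe}

Thus a generic diffeomorphism with only finitely many periodic orbits of unstable dimension at least two has a hyperbolic chain recurrent set, apart from the classes of those orbits. We do not prove the full Bonatti--D\'iaz conjecture: our arguments need a single unstable direction.

\subsection{Other Comments and Organization of the Paper}

The proof leaves the space of diffeomorphisms and comes back to it at the end. In Section~\ref{s.corners} we replace the critical points of $f$ by corners. The result is a piecewise smooth map, Lipschitz-close to $f$, which is uniformly hyperbolic but has a singular set $\Sigma$. The method is a uniform and nonlinear form of the avoidance of cancellations in \cite{BB}. It needs the hyperbolicity of dominated sets, which is established in Section~\ref{s.dom}.

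In Section~\ref{s.holes} we use the paths of cocycles of \cite{BB} to insert finitely many sinks, after which every unstable curve meets a \emph{hole} through which orbits escape. Section~\ref{s.visits} uses dissipation to show that the recurrent part of $\Sigma$ has dimension less than one and returns slowly to $\Sigma$. In Section~\ref{s.sweep} we sweep that part into the holes. The idea of compressing along a long tower and then shifting into a gap is Moreira's \cite{Mor}; the absence of gaps on the other side is overcome by a counting argument over many scales. Once $\Sigma$ is not recurrent, the corners can be smoothed. This is done in Section~\ref{s.proofs}.

\section{Definitions and Notations}

In the proof of Theorem~\ref{t.main} we may assume that $f$ is $C^\infty$ and that all its periodic orbits are hyperbolic. Let $K$ bound the derivatives of all maps considered and of their inverses. By the semi-uniform subadditive ergodic theorem \cite{Sch}, there is $\beta>0$ such that
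\begin{equation}\label{e.area}
\|\wed^2A\|\le Ce^{-2\beta n}
\end{equation}
for every product $A$ of $n$ matrices close to the derivatives of $f$ along a fine pseudo-orbit in $\bar V$. The letters $c$ and $C$ denote positive constants that may change from line to line. We work in a finite atlas of $2$-bi-Lipschitz charts.

An \emph{irrational circle} is a normally contracted periodic closed curve whose return map has irrational rotation number. Sinks, transitive hyperbolic attractors and irrational circles are called \emph{simple classes}. Each of them is open in the chain recurrent set.

\subsection{Products of Matrices}

Let $\gap B=\|B\|^2/\|\wed^2B\|$ be the ratio of the two largest singular values of $B$. The next lemma is a form of the avalanche principle \cite{GS}.

\begin{lemm}\label{l.chain}
Consider a product $M_n\cdots M_1$, where $M_n$ may be a row vector, in which some factors $B_1=M_1,B_2,\dots,B_k$ are marked. Let $W_i$ be the subproduct from $B_i$ to $B_{i+1}$ inclusive, and let $W_k$ run from $B_k$ to $M_n$. Suppose that $\|W_i\|$ is at least $\kappa_i$ times the product of the norms of its factors, and that $\gap B_i\ge12/(\kappa_{i-1}\kappa_i)$ for $i\ge2$. Then
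$$\|M_n\cdots M_1\|\ge\prod_i\frac{\kappa_i}{2}\prod_j\|M_j\|,$$
and $\|M_n\cdots M_1\|$ is at least $(\kappa_k/2)\|B_k\cdots M_1\|$ times the product of the norms of the factors that follow $B_k$.
\end{lemm}

\begin{proof}
If $\|B\|=1$, then $B$ is within $1/\gap B$ of a matrix of rank one and norm one. Hence $\|B'BB''\|\ge\|B'B\|\,\|BB''\|-3/\gap B$ whenever $\|B'\|,\|B''\|\le1$. Apply this with $B=B_i$, with $B''$ the product of all earlier factors, and with $B'$ the rest of $W_i$, after normalization. By induction $\|BB''\|\ge\kappa_{i-1}/2$, and therefore $\|B'BB''\|\ge(\kappa_i/2)\|BB''\|$.
\end{proof}

\subsection{Maps with Corners}

A \emph{map with corners} is a homeomorphism $G$ together with a finite cover of $M$ by closed \emph{cells}, on each of which $G$ agrees with a smooth local diffeomorphism defined near the cell. Distinct cells meet only in the \emph{singular set} $\Sigma$, a finite union of \emph{faces}, which are compact convex subsets of hyperplanes in charts. A \emph{branch} along an orbit segment is a choice of a cell containing each of its points, and a \emph{product} is the composition of the corresponding derivatives.

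Our maps will be Lipschitz-close to $f$, so that \eqref{e.area} holds. Given an open set $U\subset V$, the pair $(G,U)$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $(R(G)\cap V)\setminus U$ is a finite union of simple classes, disjoint from $\bar U\cup\Sigma$;
\item[(A2)] there is $\lambda>0$ such that $\|A\|\ge ce^{\lambda n}$ for every product $A$ of length $n$ in $\bar U$;
\item[(A3)] $|\xi A|\ge c\|A\|$ for every product $A$ in $\bar U$ that ends on a face with unit conormal $\xi$.
\end{itemize}
By \eqref{e.area}, (A2) and the cone criterion of \cite{BG}, applied on the compact space of branches, products in $\bar U$ are uniformly hyperbolic with one unstable direction. Consecutive products satisfy $\|BA\|\ge c\|B\|\,\|A\|$. Unstable vectors are expanded by a factor comparable to $\|A\|$, and stable vectors are multiplied by at most $C\|\wed^2A\|/\|A\|$. Condition (A3) says that faces are transverse to unstable directions. All these estimates persist along fine pseudo-orbits and under small changes of the matrices.

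A \emph{perturbation} of $G$ is a map $h\circ G$, where $h$ is a smooth diffeomorphism that is $C^1$-close to the identity and supported near $\bar U$. It has the same cells and faces as $G$, and admissibility persists.

\subsection{Two Known Results}

\begin{theo}[\cite{BB}, \S4.2]\label{t.BB}
Given $K$ and $\eps$ there is $\ell$ with the following property. Let a cocycle over a periodic orbit be bounded by $K$, have period at least $\ell$, and have no $\ell$-dominated splitting of index $d-1$. Then it is the starting point of a path of cocycles, all $\eps$-close to it, along which $\lambda_1,\dots,\lambda_{d-2}$ and $\lambda_{d-1}+\lambda_d$ are constant, and at the end of which $\lambda_{d-1}=\lambda_d$.
\end{theo}

\begin{theo}[\cite{PS2}]\label{t.PS}
Let $X$ be a compact invariant subset of the limit set of a $C^2$ diffeomorphism, isolated in the limit set. Suppose that its periodic points are hyperbolic, and that it has a dominated splitting $E\oplus F$ with $E$ uniformly contracted and $\dim F=1$. Then $X$ is the union of a hyperbolic set and finitely many irrational circles.
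\end{theo}

\section{Dominated Sets}\label{s.dom}

We need Theorem~\ref{t.PS} for sets that are not isolated. More general results of this type were announced by Crovisier, Pujals and Sambarino (see \cite{CSY}). We give a direct reduction in the case that concerns us.

\begin{prop}\label{p.dom}
Let $f$ be smooth, with hyperbolic periodic orbits. Let $X$ be a compact invariant set with a dominated splitting $E\oplus F$, where $E$ is uniformly contracted and $\dim F=1$. If $X$ contains no sink and no irrational circle, then $F$ is uniformly expanded.
\end{prop}

\begin{proof}
Otherwise, let $Y\subset X$ be minimal among the compact invariant sets on which $F$ is not uniformly expanded. It is the support of a non-periodic ergodic measure $\mu$ whose exponent along $F$ is not positive. Its proper compact invariant subsets are hyperbolic.

Let $W$ be the union of the local stable manifolds tangent to $E$ of the points of $Y$. We call these hypersurfaces \emph{plaques}, and we call \emph{transversals} the short arcs near $Y$ tangent to a narrow cone around $F$. The set $\Int W$ is forward invariant, so its measure is $0$ or $1$.

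\medskip\noindent\emph{First case: $\mu(\Int W)=1$.}
Let $Y_0$ be the set of points of $Y$ whose forward orbits never enter $\Int W$. If $Y_0$ is empty, then $Y$ attracts a neighborhood uniformly, and Theorem~\ref{t.PS} gives a contradiction. So $Y_0$ is a non-empty hyperbolic set.

Let $x\in\Int W$ be $\mu$-typical, and let $I$ be the component of $x$ in the intersection of $W$ with a transversal of fixed size centered at $x$. Then $I$ reaches an end of the transversal. If it did not, a close return of $x$ followed by holonomy along plaques would map $I$ into itself, and $x$ would be asymptotic to a periodic orbit. By closedness, $W$ contains a slab of definite width on at least one side of every plaque.

Two nearby points of $Y_0$ having slabs on the same side lie on the same plaque, since neither is interior to $W$. Hence $Y_0$ meets finitely many plaques. It therefore contains a periodic point $q$, one of whose unstable branches lies in $W$. The slab adjacent to $q$ has positive measure. So this branch has infinite length, because otherwise the slab would be attracted to a periodic orbit. Some point of the branch is on the plaque of a typical point, and its orbit comes arbitrarily close to $q$. At those times the branch crosses the plaque of $q$. Thus $q\in\Int W$, a contradiction.

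\medskip\noindent\emph{Second case: $\mu(\Int W)=0$.}
Now $Y\cap\Int W=\emptyset$, so the plaques are nowhere dense in transversals. We build an auxiliary system in which $\mu$ lifts to an isolated set.

Replace $f$ by a high iterate. Take finitely many small charts $Q_i=[-1,1]\times\mathbb B^{d-1}$, with coordinates $(u,y)$ adapted to $F$ and $E$, whose open central parts cover $Y$. In $Q_i$, cover the plaques through the closed central part by finitely many disjoint thin slabs. Choose the two faces of each slab tangent to the stable cone and disjoint from these plaques. Each slab is mapped into the central part of some chart $Q_j$, which we select.

Regard the charts as disjoint, and place them one after the other in a tube $[0,L]\times\mathbb B^{d-1}$, separated by free intervals. We have defined a map $\Phi$ from the slabs to the tube. Forward orbits in $Y$ lift to orbits of $\Phi$, so $\mu$ lifts to an invariant measure $\tilde\mu$, with the same exponents, whose support avoids the faces.

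Extend $\Phi$ to a smooth map of the tube into itself, as in the construction of a horseshoe. Near each face, stretch the $u$-coordinate monotonically until the image reaches a free interval. Between slabs, let the image cross charts with strong expansion in $u$ and constant $y$, and turn only in free intervals. Send the free intervals to the basin of a sink. The cone conditions are preserved along all orbits that avoid this basin.

To make $\Phi$ injective, let $\iota$ embed the tube in a high-dimensional ball. Thicken the embedding $x\mapsto(\Phi x,\iota x)$ to a strongly contracting tubular neighborhood, using a normal bundle that is vertical over the original slabs. We obtain an embedding of a ball into its interior, which over those slabs is a skew product above $\Phi$, and which extends to a diffeomorphism of a sphere. A $C^\infty$-small perturbation outside the support of the lifted measure makes all periodic orbits in the ball hyperbolic.

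Theorem~\ref{t.PS} applies to the limit set in the ball, minus the sink. So the ergodic components of $\tilde\mu$ are carried by sinks or irrational circles. The first is impossible because $\mu$ is not periodic. The second would give $W$ an interior point in $Y$.
\end{proof}

\section{Replacing Critical Points by Corners}\label{s.corners}

Fix a small $\eps>0$, and let $\ell$ be given by Theorem~\ref{t.BB}.

\begin{prop}\label{p.corners}
There are an admissible pair $(G,U)$, with $G$ Lipschitz $\eps$-close to $f$, an open set $Z^+$, and $\theta_0>0$ such that:
\begin{itemize}
\item[(i)] no periodic orbit in $\bar U\setminus\Sigma$ that meets $Z^+$ has an $\ell$-dominated splitting of index $d-1$;
\item[(ii)] every ergodic measure with support in $\bar U\setminus\Sigma$ and entropy larger than $\lambda_d-\theta_0$ gives positive mass to $Z^+$.
\end{itemize}
These properties persist under small perturbations supported near $\Sigma$.
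\end{prop}

Here is the idea. Near the critical set, the norm of a product of derivatives is much smaller than the product of the norms of its two halves. A fine zigzag inserted between the halves prevents this cancellation for all of its slopes at once. Each zigzag costs a constant factor, and each cancellation that it prevents gains much more. Since $f$ has no negative top exponent away from its sinks, the gain makes all products grow.

\subsection{The Critical Set}

Let $\Lambda$ be the compact set obtained from $R(f)\cap V$ by removing all simple classes. Every ergodic measure on $\Lambda$ has $\lambda_d\ge0$, since otherwise it would be a sink, and hence $\lambda_{d-1}\le-2\beta$. In the spirit of \cite{PRH,CP}, define
$$Z=\{x\in\Lambda:\ |Df^n(x)v|\le e^{-\beta n}\text{ for some unit vector $v$ and all } n\in\mathbb Z\}.$$
This set is compact and has no periodic points. The orbit closure of a point of $Z$ has no dominated splitting of index $d-1$. Conversely, a compact invariant subset of $\Lambda\setminus Z$ has such a splitting, by the Sacker--Sell criterion \cite{SS} applied to $e^\beta Df$. It is then hyperbolic by Proposition~\ref{p.dom}.

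Domination passes to limits. So there are $\eps_1\in(0,\eps/10)$ and an open set $Z^+\supset Z$ such that no cocycle $10K\eps_1$-close to $Df$, along an $\eps_1$-pseudo-orbit through $Z^+$, is $\ell$-dominated of index $d-1$. This will give (i).

Write $P_{a,b}$ for the derivative of $f$ between the times $a$ and $b$ of an orbit. Let $D$ be a large constant, to be chosen in terms of $\eps_1$, $d$ and \eqref{e.area}. A \emph{pattern} consists of times $a<t<b$ and $a'<b'$ such that
\begin{equation}\label{e.pattern}
\|P_{a,t}\|\,\|P_{t,b}\|>D\|P_{a,b}\|,\qquad b'-a'>D,\qquad \log\|P_{a',b'}\|>-\beta(b'-a')/2 .
\end{equation}

The orbit of each $z\in Z$ has a pattern. The times $a',b'$ exist because $\lambda_d\ge0$. If $a,t,b$ did not exist, then $\log D-\log\|Df^n\|$ would be subadditive on the orbit closure. By \cite{Sch} we would get $\|Df^n\|\ge ce^{-\beta n/2}$ there, and \eqref{e.area} and \cite{BG} would give domination.

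Applying this with a larger $D$, we find patterns that survive when each of the five times is increased by any element of $\{0,\dots,d\}$. By compactness, there are $T$ and a compact neighborhood $Z_1\subset Z^+$ of $Z$ such that all points near $Z_1$ have such patterns within $[-T,T]$. We may assume that $Z_1$ has no periodic point of period at most $2T+1$.

The points of $\Lambda$ whose orbits avoid $\Int Z_1$ form a hyperbolic set. So there are $\lambda_0,\kappa_0,C_2>0$ with the following property. If an orbit segment near $\Lambda$ avoids $Z_1$ except within $4T$ of its ends, then consecutive derivatives $P,P'$ along it satisfy
\begin{equation}\label{e.free}
\log\|P\|\ge\lambda_0|P|-C_2,\qquad \|P'P\|\ge\kappa_0\|P'\|\,\|P\|,
\end{equation}
where $|P|$ is the length of $P$.

\subsection{Zigzags}

A \emph{parameter} is an oriented orthonormal frame $(e_i)$ of $\R^d$ together with a vector $p$, $|p|\le\eps_1$. On a cube with edges parallel to the frame, let $\varphi$ be the distance to the boundary. The \emph{zigzag} $x\mapsto x+\varphi(x)p$ is a homeomorphism of the cube that fixes the boundary. Its derivatives are the matrices $R=I+p\otimes\nu$, with $\nu\in\{\pm e_i\}$. Its faces have conormals $\xi$ proportional to $e_i$ or $e_i\pm e_j$.

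\begin{lemm}\label{l.zigzag}
For each $m$ there is $\alpha=\alpha(m,d,\eps_1)>0$ with the following property. Given at most $m$ tuples $(A_0,\dots,A_k)$ of matrices, with $k\le m$, there is a parameter such that
$$|\xi A_kR_k\cdots R_1A_0|\ge\alpha\prod\|A_i\|$$
for each tuple and all choices of the unit conormal $\xi$ and the matrices $R_i$ of that parameter.
\end{lemm}

\begin{proof}
Assume $\|A_i\|=1$. For fixed choices, the row vector on the left is an analytic function of the parameter. Its part of degree $k$ in $p$ is $(\xi A_kp)(\nu_kA_{k-1}p)\cdots(\nu_2A_1p)\,\nu_1A_0$, and no factor vanishes identically. So some parameter makes all these finitely many functions non-zero. Compactness of the set of normalized tuples gives $\alpha$.
\end{proof}

\subsection{Placing the Zigzags}

Below, $k$ and $k_1$ denote constants that depend only on $d$. We will obtain a constant $\kappa$ that depends only on $d$ and $\eps_1$, and $D$ is chosen after it. Put $C_1=1+\log(2/\kappa)$. Choose $\eta\ll\lambda_0/(C_1+C_2+1)$, then $N_1$ very large, then $N_*\gg k_1N_1$.

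\subsubsection{General Position}

Call a finite family of small spheres \emph{sparse} if their preimages under $f^j$, $0\le j\le 2N_*$, are mutually transverse. An orbit segment of length $2N_*$ then has at most $d$ incidences with the family.

Every compact set has arbitrarily small compact neighborhoods whose boundaries lie in spheres that can be added to a given sparse family. Indeed, first take a neighborhood whose boundary avoids the finitely many points of period at most $2N_*$. Cover this boundary by balls disjoint from their first $2N_*$ iterates, and choose their radii one at a time by Sard's theorem.

\subsubsection{Sites}

Cover $Z_1$ by small compact sets $B_i\subset Z^+$, each with a neighborhood that has a constant pattern and is disjoint from its first $2T+1$ iterates. We define compact sets $Y_i$ recursively. Consider the points of $B_i$ whose iterates of order $|j|\le2T+1$ avoid the interiors of the earlier $Y_{i'}$. These points have at most $d$ incidences with the earlier $Y_{i'}$ during that time, and so do nearby points. Let $Y_i$ be a small neighborhood of them, bounded by sparse spheres.

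Each point of $Z_1$ has an iterate of order $|j|\le2T+1$ in some $\Int Y_i$. Any $2T+2$ consecutive iterates have at most $d+1$ incidences with the $Y_i$, as one sees by considering the largest index. Let $S$ be the union of the sets $f^{j+e}(Y_i)$, where $j$ runs over the five times of the pattern of $Y_i$ and $0\le e\le d$.

\subsubsection{Parameters}

A \emph{window} of a point $x$ is an interval $[i,j]\ni0$ of length at most $N_*$ such that:
\begin{itemize}
\item it contains at most $k_1+d+2$ visits of the orbit of $x$ to $\Int S$;
\item one of $i$, $i+N_1$ and one of $j$, $j-N_1$ are times of visits to $S$ in $[i,j]$.
\end{itemize}
By sparseness, the number of windows of $x$, and of visits to $S$ in them, is bounded in terms of $d$. Every window of a point near $x$ is a window of $x$.

We construct compact sets $\Delta_1,\Delta_2,\dots$ covering $S$, bounded by a second sparse family, and a parameter for each. The \emph{patch} of $\Delta_j$ is $\Delta_j\setminus\bigcup_{i<j}\Int\Delta_i$. A point lies in at most $d+1$ patches.

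Suppose that some patches have been chosen, and let $x\in S$. Consider a window of $x$. At each visit to $S$, insert either nothing, or a matrix $R$ of an earlier patch containing that point, or a matrix of the parameter still to be chosen. At the end, possibly multiply by a conormal of such a patch. The number of resulting tuples is bounded in terms of $d$. Lemma~\ref{l.zigzag} gives a parameter for all of them, which with $\alpha/2$ remains valid near $x$.

First apply this to each point of $S$ of period at most $N_*$, one after the other, taking for $\Delta_j$ a small neighborhood of it. Cover the rest of $S$ by finitely many compact sets, each with a neighborhood disjoint from its first $N_*$ iterates, and treat them in turn. Each of them is covered by finitely many sets $\Delta_j$ with valid parameters. Distinct sets of the same stage never occur at different times of one window, so they impose no conditions on each other.

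\subsubsection{The Map}

Take a very small neighborhood of $\Lambda$. All but finitely many simple classes lie in it. Remove the others from $R(f)\cap V$, and let $U$ be a small neighborhood of what remains.

Let $r$ be very small. For each patch, take the cubes of a grid of mesh $r$, aligned with its frame, that meet $\bar U$ and lie in the interiors of both the patch and $S$. Let $h$ be the corresponding zigzag on these cubes and the identity elsewhere. Put $G=f\circ h$. As $r\to0$, $G$ converges uniformly to $f$, which gives (A1).

\subsection{Proof of Proposition~\ref{p.corners}}

Consider a product $A$ of length $n$ in $\bar U$. A time is \emph{active} if the branch uses a zigzag matrix at that time. We may discard a bounded number of steps at the ends. For small $r$, comparison with orbits of $f$ gives:
\begin{itemize}
\item[(a)] at most $k$ among any $4T+1$ consecutive times are active;
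\item[(b)] every visit to $Z_1$ is within $4T$ of an active time;
\item[(c)] among any $N_*$ consecutive times, all but $k$ of the active ones are within $2T$ of all five times of a pattern whose times are active.
\end{itemize}
Indeed, at most $d$ visits to the $Y_i$ in such a range are on their boundaries. For an interior visit, one of the $d+1$ shifts of each time of the pattern misses the boundaries of the patches, and is therefore active.

Cut the orbit segment at the active times. Cut each resulting interval of length at least $3N_1$ into \emph{long} intervals of lengths in $[N_1,2N_1]$, the first and last having length exactly $N_1$. Then $A$ is a product of zigzag matrices and of derivatives $P$ of $f$ over these intervals. By (b), the latter satisfy \eqref{e.free}.

Consider a subproduct whose interior cuts are active, with at most $k_1+2$ active times. Its norm is at least $\kappa$ times the product of the norms of its factors. The same holds if it ends on a face and is multiplied by the conormal. To see this, note that as $r\to0$ the subproduct lies over a window. Split it at the occurrences of the latest patch involved, apply the choice of that parameter, and continue with the remaining subproducts. The number of splittings is bounded in terms of $d$, so $\kappa$ depends only on $d$ and $\eps_1$.

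Mark the factors $P$ with $\gap P\ge12/\kappa^2$. Long factors are marked, and their gaps also exceed $12/\min(\kappa,\kappa_0)^2$. An active pattern contains a marked factor. Indeed, $[a',b']$ consists of at most $k$ intervals, and by \eqref{e.area} and \eqref{e.pattern} the sum of their $\log\gap P$ is at least $\beta D-k\log C$. So by (a) and (c), at most $k_1$ active times separate consecutive marked factors.

Lemma~\ref{l.chain} now applies, with $\kappa_i=\kappa_0$ for two adjacent long intervals and $\kappa_i=\kappa$ otherwise. Its last assertion gives (A3). Let $s$ be the number of active times and let $Q=\sum\log\|P\|$. The first assertion gives
$$\log\|A\|\ge Q-C_1s-\eta n-C.$$

We bound $Q$ from below in two ways. By \eqref{e.free},
$$Q\ge\lambda_0n-C_2s-\eta n-C.$$
For the second bound, consider any partition of a fine pseudo-orbit close to $\Lambda$ into intervals of length at most $3N_1$. The sum of the corresponding $\log\|P\|$ is at least $-\eta n-C$. Otherwise, empirical measures on the space of partitioned pseudo-orbits would yield, by subadditivity, an ergodic measure on $\Lambda$ with $\lambda_d<0$. By (a) and (c), there are at least $cs-kn/N_*-C$ active patterns with disjoint intervals $[a,b]$, where $c$ depends only on $d$. Merging all the factors in one such interval lowers the sum by at least $\log(D/2)$. With $D$ large, we obtain
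$$Q\ge(C_1+1)s-2\eta n-C.$$
Altogether,
$$\log\|A\|\ge\max\big(\lambda_0n-(C_1+C_2)s,\ s\big)-3\eta n-C\ge\Big(\frac{\lambda_0}{C_1+C_2+1}-3\eta\Big)n-C.$$
This is (A2).

It remains to prove (ii). An orbit in $\bar U$ that avoids $Z^+$ stays away from $S$, so it is an orbit of $f$ in $\bar U\setminus Z_1$. If $U$ is close enough to $\Lambda$, all such orbits lie in a hyperbolic set of $f$ that contains no attractor: a hyperbolic set contains only finitely many, and each is disjoint from $\Lambda$. A measure on this set whose entropy equals $\lambda_d$ would be an SRB measure \cite{LY}, and its support would be an attractor. Upper semicontinuity of the entropy gives $\theta_0$. \qed

\section{Opening Holes}\label{s.holes}

\subsection{Unstable Curves}

An admissible map is \emph{generic} if no periodic orbit in $\bar U$ meets $\Sigma$, and no orbit segment in $\bar U$ meets $\Sigma$ at more than $d$ times.

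\begin{lemm}\label{l.generic}
An admissible map has generic perturbations that are arbitrarily $C^\infty$-small and supported near $\Sigma$.
\end{lemm}

\begin{proof}
By Baire's theorem it suffices to consider periods and lengths at most $n$. Take a finite-dimensional family $h_t$ whose $t$-derivatives at any $n$ distinct points near $\Sigma$ are independent. Polynomial vector fields in an embedding of $M$, multiplied by a cut-off function, provide one. For each branch, a periodic point is hyperbolic, so it depends submersively on $t$. Hence for almost every $t$ none lies on a face. Orbit segments that meet $\Sigma$ then consist of distinct points. So $d+1$ incidences with faces are independent conditions on $(x,t)$, and Sard's theorem excludes them for almost every $t$.
\end{proof}

Fix a large $n_1$. A \emph{u-curve} is a short compact arc $\gamma$ such that each of its first $n_1$ preimages lies in $\bar U$ and in a single cell, and $G^{-n_1}$ is $1$-Lipschitz on $\gamma$. Its chords lie in a narrow unstable cone. The image of a u-curve contained in $\bar U$ and in one cell is again a u-curve, if it is short. Limits of u-curves are u-curves or points. A u-curve is \emph{trapped} if all its forward iterates lie in $\bar U$.

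The next lemma is a simple version of the growth lemmas of billiard theory \cite{CM}.

\begin{lemm}\label{l.select}
Let $G$ be generic. There is $c>0$ such that, for each $n$, the following holds for all sufficiently small perturbations $g$ and all sufficiently short u-curves $\gamma$. There is an arc $\gamma'\subset\gamma$ with $|\gamma'|\ge c|\gamma|$ such that $d(g^j\gamma',\Sigma)\ge c|g^j\gamma'|$ for $0\le j<n$, as long as the iterates remain in $\bar U$.
\end{lemm}

\begin{proof}
The iterates of $\gamma$ come close to $\Sigma$ at most $d$ times. By (A3), each time we can retain a definite proportion of the current arc at a proportional distance from all faces. The derivative along the arc is comparable to the norm of the product, which is almost constant on it.
\end{proof}

For large $n$, the retained arc is longer than $\gamma$ after $n$ steps. So a trapped u-curve has iterates that contain trapped u-curves of a definite length.

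\subsection{Inserting Sinks}

\begin{prop}\label{p.holes}
There is a generic admissible pair without trapped u-curves, whose map is Lipschitz $C\eps$-close to $f$.
\end{prop}

We start from a generic perturbation $G$ of the map in Proposition~\ref{p.corners}.

\begin{lemm}\label{l.periodic}
Every trapped u-curve has an iterate that crosses the local stable manifold of a periodic orbit in $U\setminus\Sigma$ which meets $Z^+$ and has period at least $\ell$.
\end{lemm}

\begin{proof}
Fix a large $n$ and a small $\delta$. By Lemma~\ref{l.select}, a trapped u-curve of length $\delta$ contains at least $c\|A\|$ subarcs that are mapped by $G^n$ onto u-curves of length $\delta$, where $A$ is the product along the retained arc. For some $\rho=\rho(n,\delta)>0$, these subarcs are $\rho$ apart from each other and stay $\rho$ away from $\Sigma$ for $n$ steps. The constant $c$ does not depend on $n$.

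Start with an arc of length $\delta$ in the interior of an iterate of the given curve, and repeat this $q$ times. We obtain $(qn,\rho)$-separated sets whose points stay away from $\Sigma$ and satisfy $\sum\|DG^{qn}(x)\|^{-1}\ge c^q$. The proof of the variational principle gives an ergodic measure $\nu$ with entropy at least $\lambda_d+n^{-1}\log c$. It is supported on the hyperbolic set where these orbits accumulate, near which $G$ is smooth.

For large $n$ the entropy is positive, and $\nu(Z^+)>0$ by Proposition~\ref{p.corners}(ii). Anosov's closing lemma gives orbits of large period that meet $Z^+$ and pass arbitrarily close to a typical point of $\nu$. Iterates of the given curve pass arbitrarily close to that point too, and extend a definite distance on both sides.
\end{proof}

The next construction is a DA surgery \cite{Sma}, preceded by a slow deformation of the kind used in \cite{Gou,BS}. It creates no new corners.

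\begin{lemm}\label{l.model}
Let $A$ be the derivative cocycle over an orbit given by Lemma~\ref{l.periodic}. There is a diffeomorphism $F$ of the union of the tangent spaces along the orbit, $2\eps$-close to $A$ in the $C^1$ sense and equal to $A$ outside the unit balls, such that:
\begin{itemize}
\item the origins form a sink, with a closed trapping neighborhood $\Delta$ in its basin;
\item $F$ has an invariant unstable cone field, constant outside the unit balls, whose vectors grow uniformly exponentially along orbit segments outside $\Int\Delta$;
\item every bounded forward orbit outside the basin converges to one of finitely many saddles;
\item in each space, the basin contains a properly embedded hyperplane which, outside a bounded set, is a bounded graph over the stable space of $A$.
\end{itemize}
\end{lemm}

\begin{proof}
Follow the path $A_t$ of Theorem~\ref{t.BB} until the first time $t_0$ at which $\lambda_d=0$. Since $\lambda_{d-1}+\lambda_d$ is a negative constant, $\lambda_{d-1}<0$ on $[0,t_0]$. So there are frames along the orbit, continuous in $t$, in which
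$$A_t(x,y)=(\pm e^{a(t)}x,\,B_ty),\qquad \|B_t\|\le e^{-b}<1,$$
with $a(t)>0$ for $t<t_0$ and $a(t_0)=0$.

Take $t_1<t_0$ close to $t_0$, and smooth the path on $[0,t_1]$. Put $F_1(z)=A_{t(|z|)}z$, where $t(\rho)=0$ for $\rho\ge1$, $t(\rho)=t_1$ for small $\rho$, and $|\rho\,t'(\rho)|$ is very small. In the frames indexed by $t(|z|)$, both $F_1$ and its derivative are as close as we wish to the block diagonal form above. Hence $F_1$ is uniformly hyperbolic, and each orbit crosses the inner linear region at most once.

Deep inside that region, rescale the coordinates. At one point of the orbit, precompose with $(x,y)\mapsto\big(x(1-\omega\zeta(x)\zeta(|y|)),y\big)$. Here $\zeta$ is an even bump function with $\zeta(0)=1$, with $\zeta'<0$ on $(0,1)$, and vanishing beyond $1$. If $\pi$ is the period, we choose $\omega$ so that $e^{\pi a(t_1)}(1-\omega)<1$. We can let $\omega\to0$ as $t_1\to t_0$, so this change is small and preserves the cones.

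Up to sign, the first coordinate of the return map is $\psi=e^{\pi a(t_1)}x(1-\omega\zeta(x)\zeta(|y|))$. The region where $\psi/x<1$ is attracted to the origin, and $\partial_x\psi>1$ outside the basin. Bounded forward orbits outside the basin converge to the two points of $\{y=0\}$ where $\psi/x=1$. This gives the first three assertions. The last one holds for the strong stable manifold, which continues the plane $\{x=0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.holes}]
Trapped u-curves of a given diameter form a compact family, and crossing a stable manifold is an open condition. So finitely many orbits $O_i$ suffice in Lemma~\ref{l.periodic}.

For small $r$, make $G$ linear on the $\sqrt r$-neighborhood of each $O_i$, by a change whose $C^1$ size tends to $0$ with $r$. Then insert the rescaled model $z\mapsto rF(z/r)$. Remove the trapping neighborhoods $r\Delta$ from $U$. Call the resulting pair $(G_r,U_r)$.

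An orbit that meets one of the $r$-balls follows $O_i$, before and after, for a time that tends to infinity as $r\to0$. So the unstable cones of $G$ and of the model match, and the constants lost at each passage are absorbed. Thus $(G_r,U_r)$ is admissible, with constants in (A2) and (A3) that do not depend on $r$. Make $G_r$ generic by a much smaller perturbation near $\Sigma$.

Suppose that $G_r$ has trapped u-curves for arbitrarily small $r$. For fixed $n$ and small $r$, a short curve comes close to $\Sigma$ at most $d$ times in $n$ steps. Keeping the longest part at each of these times, we obtain trapped curves of a length independent of $r$, tangent to the unstable cones. If such a curve is close to some $O_i$, iterate it until it starts to leave a fixed small neighborhood of $O_i$. This must happen, since it cannot lie in the stable manifolds of the saddles of the model.

In all cases we find arcs of definite diameter whose last $n_1$ preimages avoid the modified balls, and which are therefore u-curves of $G$ up to an error tending to zero. A limit of these arcs is a trapped u-curve of $G$. One of its iterates crosses the local stable manifold of some $O_i$. This manifold is a uniform limit of hypersurfaces in the basins of the new sinks. So for small $r$ the arcs meet these basins, which is a contradiction.
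\end{proof}

\subsection{The Size of the Holes}

From now on, $(G,U)$ is given by Proposition~\ref{p.holes}. Fix compact neighborhoods $U_0\subset\Int U_1$ and $U_1\subset U$ of $R(G)\cap U$.

\begin{lemm}\label{l.size}
For each $\theta>0$ there are $L_0>0$ and a $C^1$-neighborhood of $G$ among its perturbations with the following property. If $g$ is in this neighborhood and $\gamma$ is a u-curve of $g$ of length $L\le L_0$, then there is $x\in\gamma$ such that every $L^{1+\theta}$-pseudo-orbit of $g$ starting within $L^{1+\theta}$ of $x$ leaves $U_0$.
\end{lemm}

\begin{proof}
Fix a large $n$. Apply Lemma~\ref{l.select} in successive blocks of $n$ steps, until the retained arc reaches a small fixed length or leaves $U$. Each block multiplies its length by at least $e^{\lambda n/2}$. So there are at most $Cn^{-1}\log(1/L)$ blocks. Each of them costs, in relative length and in distortion, a factor that does not depend on $n$.

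Since $G$ has no trapped u-curve, compactness gives $N$ such that, for $g$ near $G$, every u-curve of that fixed length has a subarc of definite length that leaves $\bar U$ within $N$ steps. Apply Lemma~\ref{l.select} once more to this subarc. For large $n$ and small $L$, we obtain $\gamma'\subset\gamma$ and a time $j_*$ such that
$$|\gamma'|\ge L^{1+\theta/3},\qquad g^{j_*}\gamma'\cap U_1=\emptyset,\qquad d(g^j\gamma',\Sigma)\ge c|g^j\gamma'|\quad(j<j_*),$$
and all these iterates are short.

Take $x\in\gamma'$. A pseudo-orbit as in the statement follows the branch of $x$ as long as its distance to $g^jx$ is less than $c|g^j\gamma'|$. Along nearby points, the norm of each block changes by a bounded factor, and the product of these factors is at most $L^{-\theta/6}$. By hyperbolicity, the accumulated distance at time $j$ is thus at most
$$CL^{1+5\theta/6}\|Dg^j(x)\|\le CL^{\theta/3}|g^j\gamma'|.$$
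By induction this holds up to time $j_*$.
\end{proof}

\section{Visits to the Singular Set}\label{s.visits}

\subsection{Counting Itineraries}

Fix a large $n_0$, and cover $\bar U$ with bounded overlap by very small balls of equal radius. A \emph{block} consists of a ball, a sequence of $n_0$ cells and a second ball, realized by a fine pseudo-orbit of $G$ in $\bar U$. Its \emph{weight} $w$ is the norm of the product along one realization. For all other realizations, and all maps near $G$, the norm differs from $w$ by at most a factor of $2$.

Put $c_1=\beta/\log K$. By \eqref{e.area}, a block multiplies stable vectors by at most $Ce^{-2\beta n_0}/w\le w^{-1-c_1}$. An \emph{itinerary of size $\rho$} is a sequence of consecutive blocks ending at time $0$, extended into the past until the product $W$ of their weights first satisfies $W^{-1-c_1}\le\rho$. Every fine pseudo-orbit in $\bar U$ that is infinite in the past has such an itinerary.

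\begin{lemm}\label{l.count}
There is $s_0<1$ such that the number of itineraries of size $\rho$ is at most $C\rho^{-s_0}$.

Let two $\delta$-pseudo-orbits of a map near $G$ have the same itinerary of size $\rho$ and end on the same face. Then their endpoints are within $C(\rho+\delta)$. If their last $m$ steps are exact steps of one map, the bound improves to $C(\rho+\delta e^{-\lambda m})$.
\end{lemm}

\begin{proof}
By genericity, the number of sequences of cells that can follow a given ball is bounded independently of $n_0$. The image of the ball under one of them lies along a segment, and meets at most $Cw$ balls. So the sum of $w^{-1-c_1/2}$ over the blocks starting at a given ball is at most $Ce^{-c_1\lambda n_0/2}<1/2$. Hence $\sum W^{-1-c_1/2}$ converges over all finite sequences of blocks. This gives the count, with $s_0=(1+c_1/2)/(1+c_1)$.

The difference of the two pseudo-orbits satisfies a hyperbolic linear recurrence, with errors at most $2\delta$. Its stable component at time $0$ obeys the stated bounds. The difference is parallel to the face, so by (A3) it is comparable to its stable component.
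\end{proof}

\subsection{Excluding Quick Returns}

\begin{lemm}\label{l.return}
There is $c_0>0$ with the following property. For all small $\delta$ there are perturbations $G_\delta$, converging to $G$ in the $C^\infty$ sense as $\delta\to0$, such that no $\delta$-pseudo-orbit of $G_\delta$ in $\bar U$, infinite in the past, is $\delta$-close to $\Sigma$ at two times that differ by at most $c_0\log(1/\delta)$.
\end{lemm}

\begin{proof}
Fix a large $N$. Since $G$ is generic, we can cover $G(\Sigma\cap\bar U)$ by small balls such that an orbit in $\bar U$ cannot visit the double of one of them twice within $N$ steps. On each ball take the $d$ coordinate vector fields, cut off in its double. Let $h_t$ be the time-one map of the combination of all these fields with coefficients $t$.

Suppose that a pseudo-orbit of $h_t\circ G$ is $\delta$-close to $\Sigma$ at times $0$ and $j$, where $1\le j\le m=c_0\log(1/\delta)$. Its \emph{type} consists of its itinerary of size $\delta$, its balls and cells up to time $j$, and the two faces. There are at most $C\delta^{-s_0}C^m$ types.

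Let $A$ be the product from time $1$ to time $j$, and let $\xi$ be the conormal of the second face. By (A3), one of the fields $X$ attached to the ball visited at time $1$ satisfies $|\xi AX|\ge c\|A\|$. The choice of $X$ can be made to depend only on the type.

Take two pseudo-orbits of this type, for parameters that differ by $t'$ in the coefficient of $X$ only. Their difference satisfies a hyperbolic linear recurrence with errors $O(\delta)$ and a forcing term $O(|t'|)$. The forcing acts at time $1$, and at no other time within $N$ of it. As in Lemma~\ref{l.count}, the difference at time $0$ is $O(\delta+|t'|e^{-\lambda N})$. So its $\xi$-component at time $j$ has size at least
$$\|A\|\big(c|t'|-C\delta-C|t'|e^{-\lambda N}\big).$$
This component is also $O(\delta)$, whence $|t'|\le C\delta$.

By Fubini's theorem, each type occurs for a set of parameters of measure at most $C\delta$. If $c_0$ is small, the total measure $C\delta^{1-s_0}C^m$ tends to zero.
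\end{proof}

\section{Sweeping the Singular Set into the Holes}\label{s.sweep}

\begin{prop}\label{p.sweep}
There are arbitrarily small perturbations of $G$ for which no full orbit in $U_0$ meets $\Sigma$.
\end{prop}

By Lemma~\ref{l.return}, the relevant points of $\Sigma$ are followed by towers of height proportional to $\log(1/\delta)$. Along them, a $C^1$-small perturbation can distort the unstable coordinate by a small power of $\delta$. By Lemma~\ref{l.size}, the relative size of the holes is an even smaller power.

The set to be moved has dimension less than one, but it may be locally crowded at any given scale. So we give each itinerary unit mass, and in each range of scales we remove the places that are heavy. What survives has fast-decaying mass, and after finitely many rounds nothing is left. We first prove two geometric lemmas.

\subsection{Moving a Thin Set on the Line}

\begin{lemm}\label{l.line}
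Given $a\in(0,1)$, there is $c>0$ with the following property. Let $P\subset\R$ be a union of $N\ge2$ intervals of length $r$, let $0<\tau\le c(\log N)^{-2}$, and put $w=rN^{1/a}$. Let $\cS\subset\R$ be a set such that every interval $I$ within $4w$ of $P$, with $cr/\log N\le|I|\le w$, contains an interval of length $\tau^{1/2}|I|$ in $\cS$. Then there is a smooth diffeomorphism $H$ of $\R$ with
$$H(P)\subset\cS,\qquad\tau\le H'\le2,\qquad|H-\mathrm{id}|\le2w.$$
\end{lemm}

\begin{proof}
Among the covers of $P$ by disjoint intervals that are convex hulls of groups of its components, choose one that minimizes $\sum|I|^a$. Its total length is at most $w$.

Consider consecutive intervals of the cover, of lengths $l_1,\dots,l_k$, and let $g$ be the total length of the gaps between them. Put $l=\sum l_i$ and $m=\min(l_1,l_k)$. Minimality and concavity give
$$l^a+g^a\ge(l+g)^a\ge\sum l_i^a\ge l^a+(1-a)m^a .$$
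So $g\ge c'm$, where $c'$ depends only on $a$.

Let $H_0$ have slope $2\tau$ on the cover, slope between $2\tau$ and $1$ elsewhere, and slope $1$ on most of each gap. The images of two intervals of length at least $m$ are then $c'm/2$ apart.

Group the intervals into $k_0\le C\log N$ classes according to their dyadic length, and treat the classes from longest to shortest. For an interval of length in $[m,2m)$, translate its current image into $\cS$ by an amount at most $c''m/k_0$. This is possible because the image has length at most $8\tau m$, and $\cS$ contains an interval of length $c''\tau^{1/2}m/k_0$ within that range. Use a bump function supported within $c'm/10$ of the image, with slope at most $1/(4k_0)$.

The supports in one class are disjoint, and they miss the images of all longer intervals. The composition of all these corrections has slope between $1/2$ and $2$.
\end{proof}

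\subsection{Removing the Heavy Places}

Write points of $\R^d$ as $(u,y)\in\R\times\R^{d-1}$. Boxes have sides parallel to the axes.

\begin{lemm}\label{l.box}
Given $s,\eta\in(0,1)$, there are $J$ and $b\in(0,\eta/4)$ such that the following holds for all large $\Gamma$. Let $r>0$ and $\Gamma^{-b}\le\tau\le(\log\Gamma)^{-4}$. Let $X$ be a finite family of points, with at most $N_0$ of them in any ball of radius $\Gamma r$. Let $\cS\subset\R^d$ have the following property: whenever $I\times Q$ is a box within $\Gamma^2r$ of $X$, with sides at most $\Gamma^2r$ and $|I|\ge r(\log\Gamma)^{-2}$, there is an interval $I'\subset I$ with $|I'|=\tau^{1/2}|I|$ and $I'\times Q\subset\cS$.

Then there are diffeomorphisms $\psi_j(u,y)=(u+e_j(u,y),y)$, $1\le j\le J$, supported within $\Gamma^2r$ of $X$, with
$$|e_j|\le\Gamma r,\qquad\tau/2\le1+\partial_ue_j\le3,\qquad|\partial_ye_j|\le\Gamma^{-3b},$$
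such that every ball of radius $r$ contains at most $\Gamma^{-s+\eta}N_0$ points of $\psi_J\circ\dots\circ\psi_1(X)$ outside $\cS$.
\end{lemm}

\begin{proof}
Put $a=\sqrt s$, take $a_1\in(a,1)$, and choose $J$ with $a_1^J\le\eta/2$. Define
$$R_j=r\,\Gamma^{a_1^j},\qquad N_j=N_0(R_j/R_0)^s .$$
A \emph{$j$-box} has sides comparable to $R_j$, contains at most $CN_j$ of the current points, and for each $\rho>0$ has at most $CN_j(\rho/R_j)^s$ of them within $\rho$ of its boundary. The constants may depend on $j$, but not on $\Gamma$.

We use the weak maximal inequality in the following form. Given $N$ points and an interval of length $R$ of parallel hyperplanes, one of the hyperplanes has at most $10N\rho/R$ of the points within $\rho$ of it, for every $\rho$. Call such a hyperplane \emph{light}.

Cover $X$ by boundedly overlapping cubes of side about $R_0$. Choose their faces light for the points within $10R_0$, and so that nearby parallel faces are at least $R_0/C$ apart. Remove from each cube the earlier ones, and cut what remains along these hyperplanes. This distributes $X$ among $0$-boxes with disjoint interiors.

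Let $B$ be a $j$-box with $j<J$. A cube of the grid of mesh $r$ is \emph{heavy} if it contains at least $\Gamma^{-s}N_0$ points of $B$. There are at most $C(R_j/r)^s$ heavy cubes. Apply Lemma~\ref{l.line} to their projection on the $u$-axis, and to the set of those $u$ whose whole section over $B$ lies in $\cS$. We get $H$ with
$$|H-\mathrm{id}|\le Cr(R_j/r)^a\le\Gamma^{-4b}R_{j+1},$$
provided that $b$ is small. On $B$, put $e_{j+1}=\chi\cdot(H(u)-u)$. Here $\chi$ vanishes within $R_{j+1}$ of $\partial B$, equals $1$ beyond distance $2R_{j+1}$, and has gradient at most $C/R_{j+1}$. The required bounds on $e_{j+1}$ follow.

After this move, at most $CN_{j+1}$ points of $B$ are within $5R_{j+1}$ of $\partial B$. Choose a box $B'\subset B$ whose faces are at distances between $3R_{j+1}$ and $4R_{j+1}$ from those of $B$, and are light for these points. Cut $B\setminus B'$ by light hyperplanes into boxes of size comparable to $R_{j+1}$. These are $(j+1)$-boxes, because the points near $\partial B$ have not moved. Later maps are supported in them, so they fix $B'$.

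The points now in $B'$ come from the region where $\chi=1$. Those not in $\cS$ come from cubes that are not heavy. Since $H'\ge\tau$, a ball of radius $r$ contains at most $C\tau^{-1}\Gamma^{-s}N_0$ of them. Each $J$-box contains at most $CN_J\le C\Gamma^{-s+\eta/2}N_0$ points. Finally, a ball of radius $r$ meets a bounded number of boxes.
\end{proof}

\subsection{Proof of Proposition~\ref{p.sweep}}

\noindent\emph{Part 0: Constants.}
Choose $s<1$ and $\eta>0$ with $s-\eta>s_0(1+\eta)$, and let $J,b$ be given by Lemma~\ref{l.box}. Let $\delta$ be very small, and write $G$ for the map $G_\delta$ of Lemma~\ref{l.return}. Enlarge $K$ so that it also bounds second derivatives on cells. Decrease $c_0$ so that $m=\lfloor c_0\log(1/\delta)\rfloor$ satisfies $K^{10m}\le\delta^{-1/2}$. Put
$$\rho=\delta^{2/(1-s_0)},\qquad\Gamma=e^{\lambda m/20},\qquad r_k=\rho\,\Gamma^{-4-(1+\eta)(k-1)}\quad(1\le k\le k_0).$$
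Up to bounded factors, these are fixed powers of $\delta$. Choose $k_0$, independent of $\delta$, so large that
\begin{equation}\label{e.rounds}
(r_{k_0}\Gamma^{-2})^{-s_0}\,\Gamma^{-k_0(s-\eta)}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Choose $B$ with $r_{k_0}\Gamma^{-2}\ge\delta^B$.

There will be $k_0$ rounds, and round $k$ will have $C^1$ size at most $C\eps_k$. We choose the constants backward. Take $\eps_{k_0}$ as small as desired. Given $\eps_k$, take $\theta_k\ll\eps_k$. Then take the earlier $\eps_i$ so small that the maps produced before round $k$ lie in the neighborhood that Lemma~\ref{l.size} associates with $\theta_k$. None of these choices depends on $\delta$. Put $\tau_k=\delta^{8B\theta_k}$; we may assume $\tau_k\ge\Gamma^{-b}$.

\medskip\noindent\emph{Part 1: Tiles and towers.}
Consider the points of $\Sigma$ that are endpoints of $\rho$-pseudo-orbits of $G$ in $U_0$, infinite in the past. By Lemma~\ref{l.count}, their images under $G$ are covered by $C\rho^{-s_0}$ balls of radius $C\rho$. So these images split into \emph{tiles} of diameter at most $C\delta^2$, at mutual distances at least $\rho$.

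Fix a point $z$ in each tile. If one of the first $m-1$ iterates of $z$ is outside $U_1$, then every $\rho$-pseudo-orbit from the tile leaves $U_0$, and we discard the tile. Otherwise, by Lemma~\ref{l.return}, the points $z,\dots,G^{m-1}z$ are $\delta$ away from $\Sigma$. So $G^{m-1}$ is smooth on the ball of radius $\delta^{3/2}$ around $z$, and its derivative there is $A=DG^{m-1}(z)$ up to a relative error $\delta$. On this ball use coordinates $(u,y)$ in which the $u$-axis is the direction most expanded by $A$, and the $y$-space is its orthogonal complement.

Suppose that we are given $n\le m/2$ diffeomorphisms $\phi_1,\dots,\phi_n$, supported within $\rho/10$ of the tiles. Let $h$ be $G^{j-1}\circ\phi_j\circ G^{-(j-1)}$ on the image under $G^{j-1}$ of the support of $\phi_j$, and the identity elsewhere. By Lemma~\ref{l.return}, these images are pairwise disjoint. For the same reason, if $g=h\circ G$ and $G(x)$ belongs to a tile, then
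\begin{equation}\label{e.tower}
g^m(x)=G^{m-1}\big(\phi_n\circ\dots\circ\phi_1(Gx)\big).
\end{equation}
Also, if a full orbit of $g$ in $U_0$ reaches $\Sigma$, then its last $m/2$ steps before doing so are steps of $G$.

Each $\phi_j$ will have the form $(u+e(u,y),y)$. For $j\le m/2$, the images under $DG^{j-1}(z)$ of the $u$-axis and of the $y$-space make an angle bounded below. Hence the $C^1$ size of $h$ at level $j$ is at most
\begin{equation}\label{e.size}
C\sup|\partial_ue|+CK^{2n}\sup|\partial_ye|+o(1).
\end{equation}

A map $\psi$ given by Lemma~\ref{l.box} with $\tau=\tau_k$ is split into steps as follows. Put $\psi^t=\mathrm{id}+t(\psi-\mathrm{id})$. Use the times $t_i=1-(1-\eps_k)^i$ until $1-t_i\le\eps_k\tau_k$, and then the time $1$. The increments $\psi^{t_{i+1}}\circ(\psi^{t_i})^{-1}$ satisfy $|\partial_ue|\le C\eps_k$ and $|\partial_ye|\le C\Gamma^{-2b}$. Their number is at most $C\eps_k^{-1}\log(1/\tau_k)$.

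Each round uses $J$ such maps, at levels above those of the earlier rounds. Since $\theta_k\ll\eps_k$, the total number $n$ of levels satisfies $K^n\le\Gamma^{b/4}$. By \eqref{e.size}, round $k$ has $C^1$ size at most $C\eps_k$. It moves points by at most $CK^n\Gamma r_k$, which is much less than $\Gamma^2r_k$.

\medskip\noindent\emph{Part 2: The target set.}
Let $g_k$ be the map obtained before round $k$, so that $g_1=G$. Let $\cS_k$ be the set of points $z'$ near the tiles with the following property: for every $z''$ within $\Gamma^{-\eta/2}r_k$ of $z'$, all $\Gamma^2r_k$-pseudo-orbits of $g_k$ starting at $G^{m-1}(z'')$ leave $U_0$.

We claim that $\cS_k$ satisfies the hypothesis of Lemma~\ref{l.box}, with $r=r_k$ and $\tau=\tau_k$. Let $I\times Q$ be a box as in that lemma. Take the middle third of $I$, times a point of $Q$. Its image under $G^{m-1}$ is a u-curve of $g_k$, whose length $L$ is comparable to $\|A\|\,|I|$. Let $G^{m-1}(u_0,y_0)$ be the point given by Lemma~\ref{l.size}. If $|u-u_0|\le2\tau_k^{1/2}|I|$ and $|y-y_0|\le C\Gamma^2r_k$, then $G^{m-1}(u,y)$ is within
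$$C\|A\|\big(\tau_k^{1/2}|I|+\delta\Gamma^2r_k\big)+C\Gamma^2r_k$$
of that point. Recall that $\|A\|\ge c\Gamma^{20}$, $|I|\ge r_k/\Gamma$ and $L^{\theta_k}\ge\delta^{B\theta_k}=\tau_k^{1/8}$. So both this distance and $\Gamma^2r_k$ are smaller than $L^{1+\theta_k}$. Finally, $\tau_k^{1/2}|I|\gg\Gamma^{-\eta/2}r_k$. The claim follows.

\medskip\noindent\emph{Part 3: The rounds.}
A \emph{label} $\omega$ is an itinerary of size $r_{k_0}\Gamma^{-2}$ together with a face. Let $T_k(\omega)$ be the set of endpoints, on that face, of the $\Gamma^2r_k$-pseudo-orbits of $g_k$ in $U_0$ that are infinite in the past, have this itinerary, and end with $m/2$ steps of $G$. These sets decrease with $k$. By Lemma~\ref{l.count},
$$\operatorname{diam}T_k(\omega)\le C\big(r_{k_0}\Gamma^{-2}+\Gamma^2r_ke^{-\lambda m/2}\big)\le r_k/\Gamma.$$

Let $\Psi_k$ be the composition of the maps $\phi_j$ used before round $k$. Its Lipschitz constant is bounded independently of $\delta$. We will successively declare labels \emph{dead}. A label is dead from the start if it belongs to a discarded tile, and it dies when $T_k(\omega)$ becomes empty. For each label still alive, pick a point of $\Psi_k(G\,T_k(\omega))$. Call this family $X_k$, and let $N_k$ be the largest number of its points in a ball of radius $\Gamma r_k$.

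In round $k$, apply Lemma~\ref{l.box} in each tile to $X_k$ and $\cS_k$. Declare dead the labels whose points are sent into $\cS_k$. Changing the chosen point of a label moves its image by at most $Cr_k/\Gamma$, and $\Gamma r_{k+1}=\Gamma^{-\eta}r_k$. Therefore $N_{k+1}\le\Gamma^{-s+\eta}N_k$. Lemma~\ref{l.count} gives $N_1\le C(r_{k_0}\Gamma^{-2})^{-s_0}$. By \eqref{e.rounds}, no label is alive after $k_0$ rounds.

Let $g$ be the final map, and suppose that one of its full orbits in $U_0$ contains a point $x\in\Sigma$. By Part 1, $x\in T_k(\omega)$ for some label $\omega$ and every $k$, and its tile was not discarded. So in some round $k$ the point of $\omega$ was sent into $\cS_k$. The later rounds move points by at most $C\Gamma^{-\eta}r_k$. By \eqref{e.tower}, $g^m(x)=G^{m-1}(z'')$ for some $z''$ within $\Gamma^{-\eta/2}r_k$ of $\cS_k$. The forward orbit of this point under $g$ is a $\Gamma^2r_k$-pseudo-orbit of $g_k$. So it leaves $U_0$, a contradiction. \qed

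\section{Proofs of the Theorems}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $(G,U)$ from Proposition~\ref{p.holes}, and then a very small perturbation $g$ from Proposition~\ref{p.sweep}. The chain recurrent set is upper semicontinuous among homeomorphisms. So $R(g)\cap V$ consists of finitely many simple classes and a compact invariant subset of $U_0$. The latter avoids $\Sigma$, and it is hyperbolic by (A2).

Mollify $g$ in a very small neighborhood of $\Sigma$. Since $g$ is Lipschitz $C\eps$-close to $f$, the result is a smooth diffeomorphism that is $C\eps$-close to $f$ in the $C^1$ sense. By semicontinuity again, its chain recurrent set in $V$ lies in a small neighborhood of that of $g$, where the two maps agree. It is therefore hyperbolic, except for finitely many irrational circles. A last perturbation near these circles makes the dynamics on them Morse--Smale.
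\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.index}]
Suppose that some neighborhood of $\mathcal C$ contains no periodic orbit with two unstable directions. Since $f$ is generic, the same holds in a smaller neighborhood for all nearby diffeomorphisms. By Franks' lemma, the periodic orbits of $f$ near $\mathcal C$ satisfy $\lambda_{d-1}\le-\chi$ for some $\chi>0$. Generically, every ergodic measure is a limit of periodic orbits, with convergence of the supports and of the exponents \cite[Theorem~3.8]{ABC}. So $\lambda_{d-1}\le-\chi$ for all ergodic measures on $\mathcal C$.

Assume first that $\mathcal C$ has a dominated splitting $E\oplus F$ with $\dim F=1$. Then $E$ is uniformly contracted, and both properties persist on a small filtrating neighborhood $V$. Take a nearby smooth diffeomorphism with hyperbolic periodic orbits. By Proposition~\ref{p.dom}, its chain recurrent set in $V$ is hyperbolic once the sinks and irrational circles are removed. These cannot accumulate on a hyperbolic set, so they are finite in number. Hyperbolicity in $V$ is thus open and dense near $f$, and holds for generic $f$.

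Assume now that $\mathcal C$ has no such splitting. By Corollary~\ref{c.generic}, it suffices to show that no ergodic measure $\mu$ on $\mathcal C$ has $\lambda_{d-1}+\lambda_d\ge0$. Such a measure is hyperbolic, with one positive exponent. We claim that there is a compact set $X\subset\mathcal C$, without a dominated splitting of index $d-1$, such that periodic orbits converge to $\mu$ in the weak-star topology and to $X$ in the Hausdorff topology.

If $\supp\mu$ has no such splitting, take $X=\supp\mu$. Otherwise, $\mu$ is a limit of periodic orbits in one homoclinic class that contains its support \cite[Proposition~1.4]{Cro}. Generically this class is $\mathcal C$ \cite{BC}. By \cite[Lemma~7.1]{BB}, we can then take $X=\mathcal C$.

Now \cite[Corollary~1.7]{BB} gives periodic orbits of $f$ close to $X$ whose two largest exponents are both close to $(\lambda_{d-1}(\mu)+\lambda_d(\mu))/2\ge0$. This contradicts the bound $\lambda_{d-1}\le-\chi$.
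\end{proof}

\end{document}
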